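\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\RR{\mathbb R}
\def\p{\partial}
\def\g{\gamma}
\def\k{\kappa}
\def\l{\lambda}
\def\ep{\epsilon}
\def\Om{\Omega}
\def\T{\mathbf T}
\def\N{\mathbf N}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cX{\mathcal X}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{\underline{#1}}\ }

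\begin{document}

\title[Pinch-off of $\alpha$-patches]{A single $\alpha$-SQG patch can pinch off in a smooth external flow when $\frac12<\alpha<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\frac12<\alpha<1$ we construct a bounded, simply connected, $C^\infty$ patch solution of the $\alpha$-SQG equation on the plane that splits in two in finite time, in the presence of an incompressible external flow whose spatial derivatives all stay bounded. The curvature blows up as the width of the neck vanishes, and every power rate faster than the scale-invariant one occurs. The same construction gives a collision of two identical patches. The singularity is self-induced. It is described by a self-similar spiral solution of a local equation for thin filaments.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $\alpha$-SQG equations}
We study the transport equation
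\begin{equation}\label{eq:sqg}
\p_t\omega+(v+f)\cdot\nabla\omega=0,\qquad v=-\nabla^\perp\psi,\qquad
\psi(x)=c_\alpha\int_{\RR^2}\frac{\omega(y)}{|x-y|^{2\alpha}}\,dy ,
\end{equation}
where $f=-\nabla^\perp\phi$ is a prescribed external flow. When $f=0$ this is the $\alpha$-SQG equation. The limit $\alpha\to0$ is 2D Euler, and $\alpha=\frac12$ is SQG. This paper concerns the range $\frac12<\alpha<1$, in which $v$ is more singular than $\omega$. The constant $c_\alpha>0$ only fixes the unit of time, and we take
\[
c_\alpha=\frac{3-2\alpha}{A},\qquad A=\int_\RR(1+s^2)^{-\alpha}\,ds .
\]

\subsection{The $\alpha$-SQG patch problem}
A patch is a solution of the form $\omega=\chi_{\Om_t}$. Smooth Euler patches remain smooth forever \cite{Ch}. For $\alpha>0$, local wellposedness holds in $C^\infty$ and in $L^2$-based Sobolev spaces \cite{Ro,Ga,CCCGW,GP}; the last two papers include the range considered here. Kiselev and Luo \cite{KL2} showed that for $\alpha<\frac12$ it fails in $C^{2,\beta}$ and, in a range of exponents, in $W^{2,p}$ with $p\ne2$. They also recall the main question of the subject: can a smooth patch in the whole plane become singular?

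The closest answers that we know of are the following.
\begin{itemize}
\item For small $\alpha$, patches of opposite signs that touch the boundary of a half-plane can become singular \cite{KRYZ,GP}. The same holds for patches in the plane that touch each other initially \cite{JZ2}.
\item For $\frac78<\alpha<1$, G\'omez-Serrano and Pasquariello \cite{GSP} constructed an unbounded self-similar front that forms a corner. Its profile has a slowly decaying oscillatory tail that comes in from infinity. Small localized perturbations of a flat front are instead global \cite{CGI}.
\item For $\frac12<\alpha<1$, C\'ordoba, Dom\'inguez, Lucas-Manch\'on and Mart\'inez-Zoroa \cite{CDLM} obtained blowup of classical, non-patch solutions, with data and a force in the Sobolev wellposedness regime.
\end{itemize}
To our knowledge, no singularity of a single bounded smooth patch was known for any $\alpha\in(\frac12,1)$, with or without a force.

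\subsection{Motivation}
Simulations suggest that patches break down by a change of topology. In \cite{CFMR} two patches collide, and in \cite{SD1,SD2} a filament of one patch collapses. In both cases the curvature diverges while a distance tends to zero. This agrees with the no-splash theorems for $\alpha\le\frac12$ \cite{GS,KL1,JZ1}, which forbid contact of boundaries that stay regular.

Our aim is to exhibit a mechanism by which a filament of a single patch pinches itself off. As in the work of C\'ordoba and Mart\'inez-Zoroa \cite{CM} on the porous media equation, we allow a forcing term that is uniformly smooth in space up to the singular time.

\subsection{Main results}

\begin{definition}\label{def:patch}
A \emph{smooth external flow} on $[0,T)$ is a field $f=-\nabla^\perp\phi$, where $\phi\in C^\infty(\RR^2\times[0,T))$ is supported in a fixed ball and
\[
\sup_{0\le t<T}|\phi(\cdot,t)|_{C^k(\RR^2)}<\infty\quad\text{for every }k.
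\]
A smooth family of smooth bounded open sets $\Om_t$, $0\le t<T$, is a \emph{smooth $\alpha$-patch in the flow $f$} if each boundary curve $\g(a,t)$ satisfies
\begin{equation}\label{eq:contour}
\p_t\g\times\p_a\g=\p_a\big[(\psi_{\Om_t}+\phi)(\g)\big],\qquad \psi_{\Om}=c_\alpha|\cdot|^{-2\alpha}*\chi_\Om .
\end{equation}
\end{definition}

Here $x\times y=x_1y_2-x_2y_1$. Equation \eqref{eq:contour} is the usual contour dynamics equation for the normal velocity, and it does not depend on the parametrization. By Green's theorem it implies that $\chi_{\Om_t}$ solves \eqref{eq:sqg} in the sense of distributions.

\begin{theorem}\label{thm:one}
Let $\frac12<\alpha<1$ and $\beta>\frac1{2\alpha}$. There exist $T>0$, a smooth external flow $f$ on $[0,T)$, and a connected, simply connected smooth $\alpha$-patch $\Om_t$ in the flow $f$, with $0\in\Om_t=-\Om_t$, such that
\begin{equation}\label{eq:rates}
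\max_{\p\Om_t}|\k|\sim(T-t)^{-\beta},\qquad
\dist(0,\p\Om_t)\sim(T-t)^{\frac{2\beta-1}{2-2\alpha}} .
\end{equation}
Here $\k$ is the curvature. The perimeter stays bounded, and $\p\Om_t$ stays uniformly smooth outside every neighborhood of the origin.
\end{theorem}

\begin{theorem}\label{thm:two}
For the same $\alpha$ and $\beta$ there exist $T>0$, a smooth external flow, and a smooth $\alpha$-patch in this flow of the form $D_t\cup(-D_t)$, with $D_t$ a Jordan domain, such that
\[
\max_{\p D_t}|\k|\sim(T-t)^{-\beta},\qquad \dist(D_t,-D_t)\sim(T-t)^{\frac{2\beta-1}{2-2\alpha}} .
\]
\end{theorem}

\begin{remark}\hfill
\begin{enumerate}
\item The external flow is uniformly Lipschitz, so by itself it changes distances by at most a bounded factor. The strain that closes the neck has size $(T-t)^{-1}$ and is generated by the patch.
\item As $\beta\downarrow\frac1{2\alpha}$, the radius of curvature and the width both approach the rate $(T-t)^{1/(2\alpha)}$ given by the scaling of \eqref{eq:sqg}.
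\item The proof shows that at time $T$ the patch of Theorem \ref{thm:one} consists of two pieces. They meet at the origin in cusps that wind along a logarithmic spiral.
\item We do not settle the unforced problem, and we do not reach $\alpha\le\frac12$. Time derivatives of $f$ are not claimed to stay bounded as $t\to T$.
\end{enumerate}
\end{remark}

\subsection{Outline of the proof}
The patch is a thin filament. We describe it by its centerline $z(a,t)\in\mathbb C$, parametrized by area, so that its width is $|\p_az|^{-1}$. Since $|s|^{-2\alpha}$ is integrable at infinity, a thin filament is driven mainly by its nearby parts. To leading order it obeys the local equation
\begin{equation}\label{eq:model}
\p_tz=\cM(z):=-i\,\p_a\big(|\p_az|^{2\alpha-4}\p_az\big).
\end{equation}
The proof has four steps.
\begin{enumerate}
\item We find self-similar solutions of \eqref{eq:model} whose width vanishes at one point. The profile is not perturbative. It is obtained by shooting in the pitch of a spiral.
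\item The width of these solutions shrinks faster than their length scale. Hence the patch equation differs from \eqref{eq:model} by terms that gain a power of the distance to the singularity, and by a smooth far field.
\item The linearization of \eqref{eq:model} couples a forward and a backward heat equation. We solve it near the singularity with an arbitrarily small loss in the order of vanishing.
\item We correct the solution to infinite order, absorb what remains into the external flow, and close up the filament.
\end{enumerate}

Expansions for thin vortex layers go back to Moore \cite{Mo}; see also \cite{BS}. The ellipticity of a limiting sheet equation was used to produce singularities of Euler vortex sheets in \cite{DR,CO}. Step (3) follows Kondrat'ev's method for conical points \cite{Ko}, and step (4) is a variant of Borel summation.

\subsection{Final remarks}
The assumption $\alpha>\frac12$ gives the power gain in step (2). At $\alpha=\frac12$ the gain is only logarithmic, and below $\frac12$ the leading equation is nonlocal.

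Near the singular point, the external flow cancels only a smooth far field and an error that vanishes to infinite order. Removing it is nevertheless a real problem. A filament is unstable at wavelengths comparable to its width, and the growth rates are much larger than $(T-t)^{-1}$. An unforced construction would have to control these modes through the initial data.

\subsection{Plan of the paper}
Section \ref{sec:prelim} writes the contour equation in terms of the centerline. Sections \ref{sec:profile}, \ref{sec:leading} and \ref{sec:linear} carry out steps (1), (2) and (3). The theorems are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We identify $\RR^2$ with $\mathbb C$, so that $x^\perp=ix$, and write $\jy=(1+y^2)^{1/2}$. The notation $X\sim Y$ means $X\lesssim Y\lesssim X$. We fix a smooth even cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

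Set $q=2-2\alpha\in(0,1)$. For $\frac q{q+2}<m<\frac12$ put
\begin{equation}\label{eq:exponents}
\nu=2m-q(1-m)\in(0,\alpha),\qquad p=\frac{1-m}m\in\Big(1,\frac2q\Big).
\end{equation}
The ratio $m/\nu$ takes every value in $(\frac1{2\alpha},\infty)$. We fix $m$ so that
\begin{equation}\label{eq:beta}
\frac m\nu=\beta,\qquad\text{and hence}\qquad \frac{1-m}\nu=\frac{2\beta-1}{q}.
\end{equation}

\subsection{Filaments}
For a regular curve $z(a)$ define
\[
h=|z_a|^{-1},\qquad \T=hz_a,\qquad \N=i\T,\qquad n=h\N .
\]
The arc-length derivative is $\p_s=h\p_a$, and the curvature is given by $\p_s\T=\k\N$. Since $z_a\times n=1$, the map
\begin{equation}\label{eq:X}
X(a,b)=z(a)+b\,n(a)\qquad\text{has Jacobian}\qquad J=1+b\,n_a\times n .
\end{equation}
The filament is the image of $|b|<\frac12$. If $z$ is odd, then $X(-a,-b)=-X(a,b)$.

For a function $\Phi$ on the plane let
\[
\Phi^{\rm av}=\tfrac12\big(\Phi(X(a,\tfrac12))+\Phi(X(a,-\tfrac12))\big),\qquad
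[\Phi]=\Phi(X(a,\tfrac12))-\Phi(X(a,-\tfrac12)),
\]
and
\begin{equation}\label{eq:U}
\cU_z[\Phi]=[\Phi]\,z_a-(\p_a\Phi^{\rm av})\,n .
\end{equation}

\begin{lemma}\label{lem:edges}
If $z_t=\frac14(n_t\times n_a)n+\cU_z[\Phi]$, then $X_t\times X_a=\p_a(\Phi\circ X)$ on both edges $b=\pm\frac12$.
\end{lemma}
\begin{proof}
Crossing the equation with $n$ and with $z_a$ gives $z_t\times n=[\Phi]$ and $z_t\times z_a+\frac14n_t\times n_a=\p_a\Phi^{\rm av}$. Differentiating $z_a\times n=1$ in time gives $n_t\times z_a=z_{at}\times n$. Therefore
\[
X_t\times X_a=z_t\times z_a+b\,\p_a(z_t\times n)+b^2\,n_t\times n_a .
\]
For $b=\pm\frac12$ this equals $\p_a(\Phi^{\rm av}\pm\frac12[\Phi])$.
\end{proof}

In this notation the operator in \eqref{eq:model} is
\begin{equation}\label{eq:M}
\cM(z)=-i\p_a(h^{q+1}\T)=h^q\k\,\T-\tfrac{q+1}q(\p_sh^q)\,\N .
\end{equation}

\section{Self-similar pinch-off for the model equation}\label{sec:profile}

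\begin{proposition}\label{prop:profile}
There exist $\mu>0$ and a smooth odd function $Z:\RR\to\mathbb C$ such that
\begin{equation}\label{eq:profile}
(m+i\mu)Z-yZ'=i\big(|Z'|^{-q-2}Z'\big)'
\end{equation}
and the following hold.
\begin{enumerate}[(i)]
\item $|Z'|\sim\jy^{m-1}$, and $|Z^{(k)}|\lesssim_k\jy^{m-k}$ for all $k\ge0$.
\item For $y>0$ the curvature of $Z$ is positive, and $|Z|'\gtrsim|Z'|$.
\item $|Z(y)-Z(y')|\sim\big|\int_y^{y'}|Z'|\big|$ for all $y,y'$.
\end{enumerate}
\end{proposition}

\subsection{Reduction to a system of ODEs}
Consider the following system in the variable $s$, where $d:=g-\xi$:
\begin{equation}\label{eq:ode}
H_s=\frac{q\zeta}{q+1},\qquad g_s=1-\frac{g\zeta}{(q+1)H},\qquad
\xi_s=m+\frac{\zeta d}{H},\qquad \zeta_s=\mu-\frac{\xi d}H .
\end{equation}
The initial data are $H(0)=1$ and $g(0)=\xi(0)=\zeta(0)=0$. Then $H$ is even, the other unknowns are odd, and
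\begin{equation}\label{eq:d}
d_s=1-m-\frac{g\zeta}{(q+1)H}-\frac{\zeta d}H .
\end{equation}

Given a solution, define
\[
h=H^{1/q},\qquad y=hg,\qquad \k=\frac dH,\qquad \T=e^{i\int_0^s\k},\qquad Z=\frac{\xi+i\zeta}{m+i\mu}\,\T .
\]
By \eqref{eq:ode}, $y_s=h$ and $Z_s=\T$. So $s$ is arc-length, and $Z'=\T/h$ when $Z$ is viewed as a function of $y$. Both sides of \eqref{eq:profile} equal $(-d+i\zeta)\T$. It remains to find a global solution of \eqref{eq:ode} with the right behavior.

\subsection{The shooting argument}

\begin{lemma}\label{lem:shoot}
For some $\mu>0$ the solution of \eqref{eq:ode} is global, and $\zeta>0$, $d>0$ for all $s>0$.
\end{lemma}
\begin{proof}
For $\mu>0$ and small $s>0$ we have $\zeta\approx\mu s$ and $d\approx(1-m)s$. As long as both remain positive, \eqref{eq:ode} gives
\begin{equation}\label{eq:apriori}
ms\le\xi\le g\le s,\qquad 0\le\zeta\le\mu s,\qquad 1\le H\le1+\mu s^2 .
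\end{equation}
In particular the solution continues to exist, and
\begin{equation}\label{eq:key}
m\zeta\le\mu g .
\end{equation}

\step{Step 1: Exits are transversal.}
Let $s_0$ be the first positive zero of $\zeta d$.

Suppose $\zeta(s_0)=0$, so that $\zeta_s(s_0)\le0$. Then $d(s_0)>0$, since otherwise $\zeta_s=\mu$. If $\zeta_s(s_0)=0$, then at $s_0$
\[
H\zeta_{ss}=-md-(1-m)\xi<0 .
\]
This would make $\zeta$ negative just before $s_0$. Hence $\zeta_s(s_0)<0$.

Suppose instead that $d(s_0)=0$ and $d_s(s_0)=0$. By \eqref{eq:d}, at $s_0$ we have $g\zeta=(1-m)(q+1)H$. Thus $g_s=m$, $\zeta_s=\mu$ and $gH_s/H=q(1-m)$. Using \eqref{eq:key},
\[
-(q+1)H\,d_{ss}=\mu g+m\zeta-q(1-m)\zeta\ge\nu\zeta>0 .
\]
This is impossible for the same reason, so $d_s(s_0)<0$.

It follows that the sets $S_\zeta$ and $S_d$ of those $\mu>0$ for which the solution exits through $\zeta=0$, respectively $d=0$, are disjoint and open.

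\step{Step 2: Both exits occur.}
For $\mu=0$ we have $\zeta\approx-m(1-m)s^3/3$ and $d\approx(1-m)s$ near $s=0$. By continuous dependence, all small $\mu>0$ belong to $S_\zeta$.

For large $\mu$, multiply $s,g,\xi$ by $\mu^{1/2}$ and $\zeta$ by $\mu^{-1/2}$. The first three equations in \eqref{eq:ode} do not change, and the last becomes $\zeta_s=1-\mu^{-2}\xi d/H$. The limit system as $\mu\to\infty$ has the global solution with
\[
\zeta=s,\qquad H=1+\frac{qs^2}{2(q+1)},\qquad g=H^{-1/q}\int_0^sH^{1/q}.
\]
Here $g/s\to\frac q{q+2}<m$. If $d$ were nonnegative for all $s>0$, we would have $g\ge\xi\ge ms$. So $d$ takes negative values while $\zeta>0$. Hence all large $\mu$ belong to $S_d$.

Since $(0,\infty)$ is connected, some $\mu$ belongs to neither set.
\end{proof}

\subsection{Proof of Proposition \ref{prop:profile}}
Take $\mu$ from Lemma \ref{lem:shoot}. Then \eqref{eq:apriori} and \eqref{eq:key} hold for all $s>0$.

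\step{Step 1: Geometry.}
Let $r=|\xi+i\zeta|=|m+i\mu|\,|Z|$. By \eqref{eq:ode},
\[
rr_s=m\xi+\mu\zeta\ge m^2s .
\]
Since $r\lesssim s$, we get $r_s\gtrsim1$. Together with $\k=d/H>0$, this proves (ii).

It also gives (iii) for two points on the same half of the curve. For points on opposite halves, at arc-length distances $s\ge s'$ from the origin, the chord is $|Z(s)+Z(s')|$. This is at least $|Z(s)|-|Z(s')|\gtrsim s-s'$, and also at least $2|Z(s)|-(s-s')$. One of these two bounds is $\gtrsim s$.

\step{Step 2: An upper bound for the width.}
By $\xi\le g$ and \eqref{eq:key},
\[
m(\log y)_s=\frac mg\le\frac{m\xi+\mu\zeta}{\xi^2+\zeta^2}=(\log r)_s .
\]
Hence $y\lesssim s^{1/m}$ and $h=y/g\lesssim s^p$ for $s\ge1$. Since $qp<2$,
\begin{equation}\label{eq:eps}
\ep:=H/s^2\lesssim s^{-(2-qp)}\to0 .
\end{equation}

\step{Step 3: Asymptotics.}
Put $\cD=s\p_s$, $P=s\zeta/H$, $Q=sd/H$ and $x=\xi/s$. Note that $g/s=x+\ep Q$. The system becomes
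\begin{equation}\label{eq:PQ}
\begin{aligned}
\ep\cD P&=\mu-xQ+\ep P\big(1-\tfrac{q}{q+1}P\big),\\
\ep\cD Q&=1-m-\tfrac{x+\ep Q}{q+1}P+\ep Q\big(1-P-\tfrac{q}{q+1}P\big),\\
\cD x&=m-x+\ep PQ,\qquad\qquad \cD\log h=\tfrac1{q+1}P .
\end{aligned}
\end{equation}
We have $P,Q>0$, $x\ge m$, $\ep P\le\mu$ and $\ep Q\le1$. Adding the first two equations gives
\[
\ep\cD(P+Q)\le2\mu+2-\tfrac m{q+1}(P+Q).
\]
So $U=(P,Q)$ is bounded for $s\ge1$. By \eqref{eq:eps}, it follows that $x=m+O(s^{-c})$ for some $c>0$.

Introduce the variable $\vartheta=\int_1^s\frac{ds}{s\ep}$, which grows at least like a power of $s$. Then
\[
\frac{dU}{d\vartheta}=B(U-U_*)+O(s^{-c}),\qquad
B=-m\begin{pmatrix}0&1\\ \frac1{q+1}&0\end{pmatrix},\qquad U_*=\Big((q+1)p,\frac\mu m\Big).
\]
The eigenvalues of $B$ are real and nonzero, $U$ is bounded, and $d\log s/d\vartheta=\ep\to0$. Integrating the stable component forward and the unstable one from infinity gives $U-U_*=O(s^{-c})$. Thus $\cD\log h=p+O(s^{-c})$, and so $h\sim s^p$ and $y\sim s^{1/m}$ for $s\ge1$.

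\step{Step 4: Higher derivatives.}
We show by induction that every $\cD^kU$ is bounded. Assume this for all orders below $k$. By the last line of \eqref{eq:PQ}, $\cD^jx$ and $\ep^{-1}\cD^j\ep$ are bounded for $j\le k$.

Applying $\cD^{k-1}$ to the first two equations shows that $V=\cD^kU=O(\ep^{-1})$. So $V$ grows at most polynomially in $\vartheta$. Applying $\cD^k$ gives
\[
\frac{dV}{d\vartheta}=(B+o(1))V+O(1).
\]
This system has an exponential dichotomy for large $\vartheta$, so its polynomially bounded solutions are bounded.

Finally, $\cD\T=iQ\T$, $y\p_y=(x+\ep Q)\cD$ and $Z'=\T/h$. These identities give (i). \qed

\subsection{The collapsing solution}
Define
\begin{equation}\label{eq:z0}
R=R(t)=\big(\nu(T-t)\big)^{1/\nu},\qquad z_0(a,t)=R^{m+i\mu}Z(a/R).
\end{equation}
Since $R_t=-R^{1-\nu}$, equation \eqref{eq:profile} says exactly that $\p_tz_0=\cM(z_0)$.

We measure the distance to the singularity by
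\[
\rho=(a^2+R^2)^{1/2}.
\]
At distance $\rho$, the filament has length scale $\rho^m$, width $\rho^{1-m}$ and time scale $\rho^\nu$. Its aspect ratio $\rho^{1-2m}$ tends to zero because $m<\frac12$.

\section{Leading order dynamics of a thin filament}\label{sec:leading}

\subsection{Function spaces}
Let $a_0>0$ be small. We work on $|a|\le8a_0$, $0<R\le a_0$. Let $\cA^e$ be the space of smooth functions $u(a,t)$ with
\[
|(\rho\p_a)^k(R\p_R)^ju|\le C_{k,j}\,\rho^e\qquad\text{for all }k,j,
\]
the best constants being its seminorms. By Proposition \ref{prop:profile}, $z_0\in\cA^m$ and $\p_tz_0\in\cA^{m-\nu}$. We use three further spaces:
\begin{itemize}
\item $\cV^e$ consists of the odd $u\in\cA^{m+e}$ with $\p_tu\in\cA^{m-\nu+e}$;
\item $\cF^e$ consists of the odd functions in $\cA^{m-\nu+e}$ on the smaller set $|a|\le a_0$;
\item $\cP$ consists of the smooth real functions $\phi(x,t)$ on $|x|\le1$ that are even in $x$ and have all $\nabla_x^k(R\p_R)^j\phi$ bounded.
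\end{itemize}
Fix the exponent
\[
\sigma=\tfrac12\min\{(1-2m)(2\alpha-1),\ \nu\}>0 .
\]
A curve $z=z_0+w$ is \emph{admissible} if $w\in\cV^\sigma$ and $|\p_a^kw|\le\ep_0\rho^{m-k}$ for $k\le3$.

We first choose $\eta>0$ small, depending only on $Z$, and then $\ep_0$ and $a_0$ small. On an interval $|a'-a|\le2\eta\rho$, the derivative $z_a$ of an admissible curve then varies by a small relative amount.

\begin{lemma}\label{lem:geometry}
Let $z$ be admissible, let $|b|,|b'|\le2$, and write $\rho'=\rho(a',t)$. Then
\[
|X(a,b)-X(a',b')|\sim
\begin{cases}
\rho^{m-1}|a-a'|+\rho^{1-m}|b-b'|,&|a-a'|\le\eta\rho,\\
(\rho+\rho')^m,&|a-a'|\ge\eta\rho .
\end{cases}
\]
The second estimate also holds if the two points come from different admissible curves.
\end{lemma}
\begin{proof}
In the first case $X_a$ stays close to $z_a(a)$, which is orthogonal to $n(a)$. In the second case, Proposition \ref{prop:profile} gives the estimate for $|z_0(a)-z_0(a')|$. The terms $w$ and $bn$ contribute only $O(\ep_0+a_0^{1-2m})(\rho+\rho')^m$.
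\end{proof}

For admissible $z$ and $\phi\in\cP$, define the potential of the neck and the residual by
\begin{align}
\psi_z(x)&=c_\alpha\int_\RR\int_{-1/2}^{1/2}\frac{\chi(a/2a_0)\,J(a,b)}{|x-X(a,b)|^{2\alpha}}\,db\,da,\label{eq:psiz}\\
\cR(z,\phi)&=z_t-\tfrac14(n_t\times n_a)n-\cU_z[\psi_z+\phi].\label{eq:res}
\end{align}
The function $\psi_z$ is even, so $\cR(z,\phi)$ is odd in $a$. The linearized model operator is
\[
\cL u=\p_tu-D\cM(z_0)u .
\]
It maps $\cV^e$ continuously to $\cF^e$.

\subsection{The potential of a thin layer}

\begin{lemma}\label{lem:layer}
Let $z$ be a smooth regular curve on an interval $I$, with $|I|\sup|z_{aa}|$ small compared with $\inf|z_a|$. Let $\theta\in C_c^\infty(I)$. For small $\delta>0$ put
\[
\Psi(x)=c_\alpha\int_I\int_{-1/2}^{1/2}\frac{\theta(a)(1+\delta b\,n_a\times n)}{|x-z(a)-\delta b\,n(a)|^{2\alpha}}\,db\,da ,
\]
and form $\Psi^{\rm av}$ and $[\Psi]$ on the edges $z\pm\frac\delta2n$. Then, on compact subsets of the interior of $\{\theta=1\}$,
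\begin{equation}\label{eq:layer}
\delta^{2\alpha-1}\big(\delta^{-1}[\Psi]z_a-(\p_a\Psi^{\rm av})n\big)=\cM(z)+O(\delta^{2\alpha-1}).
\end{equation}
The error bound holds for all derivatives in $a$, and in any parameters on which $z$ depends smoothly. It is uniform over bounded families.
\end{lemma}
\begin{proof}
\step{Step 1: A one-dimensional integral.}
For $G\in C_c^\infty(\RR)$, small $d\neq0$, and any $K\ge2$,
\begin{equation}\label{eq:1d}
\int_\RR\frac{G(w)\,dw}{(w^2+d^2)^\alpha}=|d|^{1-2\alpha}\big(A\,G(0)+d^2\Pi(d)\big)+S(d),
\end{equation}
where $\Pi$ is a polynomial, $S\in C^K$, and both depend linearly and continuously on $G$.

To see this, subtract from $G$ on $|w|\le1$ its Taylor polynomial of degree $2K$. The remainder contributes a $C^K$ function of $d$, and odd monomials contribute nothing. For an even monomial,
\[
\int_{-1}^1\frac{w^{2j}\,dw}{(w^2+d^2)^\alpha}=|d|^{2j+1-2\alpha}\int_{|u|<1/|d|}\frac{u^{2j}\,du}{(1+u^2)^\alpha}.
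\]
Expand the last integrand for $|u|>2$ and integrate term by term. No logarithms occur, since $2\alpha$ is not an integer. The result is $A_j|d|^{2j+1-2\alpha}$ plus an analytic function of $d^2$, and $A_0=A$ because $2\alpha>1$.

\step{Step 2: The potential of one curve.}
Let $\ep=(\ep_1,\ep_2)$ be small. Consider the curve $\Gamma=z+\ep_1n$, the density $\theta\,\Gamma_a\times n$ on it, and the point $x=\Gamma(a)+\ep_2n(a)$.

The vector $n(a)$ makes an angle $O(\ep_1)$ with the normal of $\Gamma$. So the point $\Gamma(a_*)$ nearest to $x$ and the signed distance $d$ satisfy
\[
a_*=a+O(|\ep|^2),\qquad d=\ep_2\big(h+O(|\ep|^2)\big),
\]
with error terms that are smooth in $(a,\ep)$.

The function $a'\mapsto|x-\Gamma(a')|^2$ is uniformly convex on $I$. We can therefore write it as $w^2+d^2$, where $w=w(a')$ is a smooth increasing change of variable. At $a_*$ we have $w_{a'}^2=|\Gamma_a|^2(1-\k_\Gamma d)$. In the variable $w$, the density becomes a smooth function $G$ with
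\[
G(0)=\frac{(\Gamma_a\times n)(a_*)}{|\Gamma_a(a_*)|\sqrt{1-\k_\Gamma d}}=h\big(1+\tfrac12\k h\ep_2\big)+O(|\ep|^2).
\]
By \eqref{eq:1d}, $c_\alpha$ times the potential of this density at $x$ is
\begin{equation}\label{eq:onecurve}
|\ep_2|^{1-2\alpha}\Big((q+1)h^q\big(1+\tfrac12\k h\ep_2\big)+O(|\ep|^2)\Big)+S(a,\ep).
\end{equation}
Here the $O(|\ep|^2)$ term is smooth and $S$ is $C^K$, jointly in $a$, $\ep$ and the parameters.

\step{Step 3: Integration across the layer.}
The value of $\Psi$ on the edge $b_0=\pm\frac12$ is the integral of \eqref{eq:onecurve} over $|b|<\frac12$, with $\ep=(\delta b,\delta(b_0-b))$. The term $S$ contributes $O(1)$ to $\Psi^{\rm av}$ and $O(\delta)$ to $[\Psi]$. Also
\[
\int|b_0-b|^{1-2\alpha}\,db=\frac1q,\qquad\int|b_0-b|^{1-2\alpha}(b_0-b)\,db=\pm\frac1{q+1}.
\]
Since $\delta\le\delta^{2\alpha-1}$, we obtain
\[
\delta^{2\alpha-1}\Psi^{\rm av}=\tfrac{q+1}qh^q+O(\delta^{2\alpha-1}),\qquad
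\delta^{2\alpha-2}[\Psi]=\k h^{q+1}+O(\delta^{2\alpha-1}).
\]
Comparison with \eqref{eq:M} proves \eqref{eq:layer}, because $K$ was arbitrary.
\end{proof}

\subsection{Comparison with the model equation}

\begin{proposition}\label{prop:consistent}\hfill
\begin{enumerate}[(a)]
\item There is $\phi_0\in\cP$ such that $\cR(z_0,\phi_0)\in\cF^{3\sigma/2}$.
\item Let $z$ be admissible, $\phi\in\cP$ and $e\ge\sigma$. For every $u\in\cV^e$ such that $z+u$ is admissible, there is $\pi\in\cP$ with
\[
E:=\cR(z+u,\phi-\pi)-\cR(z,\phi)-\cL u\in\cF^{e+\sigma}.
\]
Moreover, $\pi\to0$ in $\cP$ and $E\to0$ in $\cF^{e+\sigma}$ as $u\to0$ in $\cV^e$.
\end{enumerate}
\end{proposition}
\begin{proof}
We estimate derivatives at a fixed point $(a_*,t_*)$ with $|a_*|\le a_0$. Put
\[
\l=\rho(a_*,t_*),\qquad\delta=\l^{1-2m},\qquad\text{so that}\quad\delta^{2\alpha-1}\le\l^{2\sigma}.
\]
In this proof, a bound $O(\l^{c})$ includes all derivatives with respect to $\l\p_a$, $\l^m\nabla_x$ and $R\p_R$. For functions of $x$ it is meant near the cross-section $X(a_*,\cdot)$. The constants do not depend on the point.

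Let $\chi_*(a)=\chi\big(\frac{a-a_*}{\eta\l}\big)$. Split $\psi_z=\psi_z^{\rm near}+\psi_z^{\rm far}$ by inserting $\chi_*$ and $1-\chi_*$ in \eqref{eq:psiz}.

\step{Step 1: The near field.}
The rescaled curve $\hat z(\hat a)=\l^{-m}z(a_*+\l\hat a)$ is bounded in $C^\infty$, and $X=\l^m(\hat z+\delta b\hat n)$. So $\psi_z^{\rm near}(\l^mx)=\l^{1-2\alpha m}\Psi(x)$, with $\Psi$ as in Lemma \ref{lem:layer}. We have the identity
\begin{equation}\label{eq:count}
\l^{1-2\alpha m-m}=\l^{m-\nu}\delta^{2\alpha-1}.
\end{equation}
Thus Lemma \ref{lem:layer} gives
\begin{equation}\label{eq:near}
\cU_z[\psi_z^{\rm near}]=\cM(z)+O(\l^{m-\nu+2\sigma}).
\end{equation}
Apply the lemma to the family $z+\tau\l^{-e}u$, $0\le\tau\le\l^e$, and differentiate in $\tau$. This shows that the error in \eqref{eq:near} changes by $O(\l^{m-\nu+e+2\sigma})$ when $z$ is replaced by $z+u$. Since $z-z_0$ and $u$ belong to $\cV^\sigma$, we also have
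\[
\cM(z+u)-\cM(z)-D\cM(z_0)u=O(\l^{m-\nu+e+\sigma}).
\]

\step{Step 2: Regular potentials.}
Write $[\Phi]=\int_{-1/2}^{1/2}\nabla\Phi(X)\cdot n\,db$ in \eqref{eq:U}. This shows that if $\Phi=O(\l^c)$, then
\begin{equation}\label{eq:regular}
\cU_z[\Phi]=O(\l^{c-m}),\qquad(\cU_{z+u}-\cU_z)[\Phi]=O(\l^{c-m+e}).
\end{equation}
If $\phi\in\cP$, then $\phi-\phi(0,t)=O(\l^{2m})$ by evenness. So \eqref{eq:regular} applies to $\phi$ with $c-m=m\ge m-\nu+2\sigma$.

Similarly, $(n_t\times n_a)n=O(\l^{m-\nu}\delta^2)$, and this term changes by $O(\l^{m-\nu+e}\delta^2)$ when $z$ is replaced by $z+u$.

\step{Step 3: The far field.}
We treat two kernels $k(x;a,b)$ at once. The first is the integrand of $\psi_z$, and for it we put $e=0$. The second is the integrand of $\psi_{z+u}-\psi_z$. Choose $e'\in(e-\frac\sigma2,e]$ such that $(1+e')/m-2\alpha$ is positive and not an integer. This is possible since $2\alpha m<1$. Let $N$ be the integer part of this number.

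By Lemma \ref{lem:geometry},
\begin{align*}
|\nabla_x^jk|&\lesssim\rho^{e'}(\rho+\l)^{-m(2\alpha+j)}&&\text{for $x$ near $X(a_*,\cdot)$ and $\chi_*(a)\ne1$},\\
|\nabla_x^jk|&\lesssim\rho^{e'-m(2\alpha+j)}&&\text{for $|a|\ge R$ and $|x|\le c\rho^m$},
\end{align*}
where $\rho=\rho(a,t)$ and $c>0$ is small. The same bounds hold after applying powers of $R\p_R$.

Let $k_N$ be the Taylor polynomial of $k$ of degree $N$ at $x=0$, and define
\[
\pi(x,t)=\iint\big(1-\chi(a/R)\big)\,k_N(x;a,b)\,db\,da .
\]
This polynomial does not depend on $(a_*,t_*)$, and it is even by symmetry. Since $e'-m(2\alpha+j)>-1$ for $j\le N$, it belongs to $\cP$. We claim that
\begin{equation}\label{eq:far}
\iint(1-\chi_*)\,k\,db\,da-\pi=O(\l^{1+e'-2\alpha m}).
\end{equation}

Fix a large constant $C$, and recall that $|x|\lesssim\l^m$. On the set $\rho\le C\l$, the two terms contribute at most
\[
\l^{-2\alpha m}\int_{\rho\le C\l}\rho^{e'}\,da\qquad\text{and}\qquad\sum_{j\le N}\l^{mj}\int_{\rho\le C\l}\rho^{e'-m(2\alpha+j)}\,da .
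\]
On the set $\rho\ge C\l$ both cutoffs vanish, and Taylor's formula bounds the contribution by
\[
\l^{m(N+1)}\int_{\rho\ge C\l}\rho^{e'-m(2\alpha+N+1)}\,da .
\]
By the choice of $N$, all three expressions are $\lesssim\l^{1+e'-2\alpha m}$. Derivatives are estimated in the same way. This proves \eqref{eq:far}.

By \eqref{eq:count} and \eqref{eq:regular}, applying $\cU_z$ or $\cU_{z+u}$ to the left side of \eqref{eq:far} gives $O(\l^{m-\nu+e+3\sigma/2})$.

\step{Step 4: Conclusion.}
For (a), take $\phi_0=-\pi$ for the first kernel with $z=z_0$. Then use $\p_tz_0=\cM(z_0)$ and Steps 1--3.

For (b), take $\pi$ for the second kernel. The near field and the term $(n_t\times n_a)n$ were treated in Steps 1 and 2. The remaining part of $-E$ is
\[
\cU_{z+u}\big[\psi^{\rm far}_{z+u}-\psi_z^{\rm far}-\pi\big]+(\cU_{z+u}-\cU_z)\big[\psi_z^{\rm far}+\phi\big].
\]
The first term is controlled by Step 3. For the second, Step 3 writes $\psi_z^{\rm far}$ as an element of $\cP$ plus a remainder as in \eqref{eq:far}, and then \eqref{eq:regular} applies.

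In each bound on $\pi$ and $E$, the constant carries a factor of a seminorm of $u$. This gives the last assertion.
\end{proof}

\section{Solvability of the linearized equation}\label{sec:linear}

\begin{proposition}\label{prop:linear}
Let $F\in\cF^e$ and $e'<e$. There is $u\in\cV^{e'}$ such that $\cL u=F$ for $\rho\le a_0/4$.
\end{proposition}

\subsection{A forward and a backward heat equation}
Evaluating $h,\T,\N$ at $z_0$, we have
\[
D\cM(z_0)u=\p_a\big(h^{q+2}Mu_a\big),\qquad M\T=(q+1)\N,\quad M\N=\T .
\]
The matrix $M$ has eigenvalues $\pm\sqrt{q+1}$, with eigenvectors $\T\pm\sqrt{q+1}\,\N$. Let $U=(U_+,U_-)$ and $\tilde F$ be the components of $u$ and $F$ in this frame. With $y=a/R$ and $\mathsf J={\rm diag}(1,-1)$, the equation $\cL u=F$ becomes
\begin{equation}\label{eq:system}
\p_tU=R^{2-\nu}D(y)\,\mathsf J\,U_{aa}+R^{1-\nu}B_1(y)U_a+R^{-\nu}B_0(y)U+\tilde F .
\end{equation}
Here $D$ is a scalar and $B_1,B_0$ are real matrices. The frame rotates with $z_0$, so these coefficients depend only on $y$. By Proposition \ref{prop:profile},
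\begin{equation}\label{eq:coeff}
D\sim\jy^{2-\nu},\qquad B_1=O(\jy^{1-\nu}),\qquad B_0=O(\jy^{-\nu}),
\end{equation}
and each derivative gains a factor $\jy^{-1}$.

Put $\vartheta=-\log R$, so that $\p_t=R^{-\nu}(\p_\vartheta+y\p_y)$. For $U=R^{\g'}W(y,\vartheta)$, equation \eqref{eq:system} reads
\begin{equation}\label{eq:W}
\p_\vartheta W+P_{-\g'}W=G,\qquad G=R^{\nu-\g'}\tilde F,
\end{equation}
where, for $\Lambda\in\mathbb C$,
\[
P_\Lambda W=(\Lambda+y\p_y)W-D\mathsf JW''-B_1W'-B_0W .
\]

\subsection{The resolvent}
Fix $\g\in\RR$ and $\ep=\nu/4$. We give the two components slightly different weights, $\varpi_\pm=\jy^{-2\g-1\mp\ep}$. Define spaces $\cX$ and $\cH$ of $\mathbb C^2$-valued functions by
\[
\|W\|_\cX^2=\sum_\pm\int|W_\pm|^2\varpi_\pm\,dy,\qquad\|W\|_\cH^2=\|W\|_\cX^2+\|\sqrt D\,W'\|_\cX^2 .
\]

\begin{lemma}\label{lem:resolvent}
For all $\g'$ with $|\g'-\g|<\ep/4$, apart from a countable set, the operator $P_\Lambda$ has an inverse $\cX\to\cH$ that is continuous in $\Lambda$ and uniformly bounded on the line $\re\Lambda=-\g'$.
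\end{lemma}
\begin{proof}
Let $\Lambda$ lie in the strip $\Sigma=\{|\re\Lambda+\g|<\ep/4\}$.

\step{Step 1: An energy inequality.}
Suppose $W\in\cH$ and $P_\Lambda W\in\cX$. We pair $\mathsf JP_\Lambda W$ with $W$ in $\cX$. Since $(y\varpi_\pm)'/\varpi_\pm=-2\g\mp\ep+O(\jy^{-2})$,
\[
\pm\re\int(\Lambda W_\pm+yW_\pm')\overline{W_\pm}\,\varpi_\pm\ge\int\Big(\frac\ep4-C\jy^{-2}\Big)|W_\pm|^2\varpi_\pm .
\]
The second order terms give $\|\sqrt DW'\|_\cX^2$ after an integration by parts. By \eqref{eq:coeff}, all remaining terms, including those that couple the two components, are bounded by
\[
C\,\|\jy^{\ep-\nu/2}W\|_\cX\,\|W\|_\cH .
\]
The integrations by parts are justified by inserting $\chi(y/L)^2$ and letting $L\to\infty$. Since $\ep<\nu/2$, there are constants $c,C_0,Y>0$, independent of $\Lambda\in\Sigma$, such that
\begin{equation}\label{eq:garding}
\re\langle\mathsf JP_\Lambda W,W\rangle_\cX\ge c\|W\|_\cH^2-C_0\|\mathbf 1_YW\|_\cX^2 ,
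\end{equation}
where $\mathbf 1_Y$ is the indicator function of $[-Y,Y]$.

\step{Step 2: Fredholm theory.}
By \eqref{eq:garding}, $\tilde P_\Lambda=P_\Lambda+C_0\mathsf J\mathbf 1_Y$ is injective, with $\|W\|_\cH\lesssim\|\tilde P_\Lambda W\|_\cX$. It is also onto $\cX$. Indeed, the Dirichlet problems on $[-L,L]$ are solvable by the Lax--Milgram lemma, with the same bound, and we may pass to a weak limit.

The inverse is holomorphic in $\Lambda$ by the resolvent identity, and $\mathbf 1_Y\tilde P_\Lambda^{-1}$ is compact on $\cX$. Moreover,
\begin{equation}\label{eq:fredholm}
P_\Lambda\tilde P_\Lambda^{-1}=I-C_0\mathsf J\mathbf 1_Y\tilde P_\Lambda^{-1}.
\end{equation}

\step{Step 3: Large imaginary parts.}
Multiply $P_\Lambda W$ by $\chi(y/Y)^2\overline W$, integrate, and take the imaginary part. This gives
\[
|\im\Lambda|\,\|\mathbf 1_YW\|_\cX^2\lesssim\|W\|_\cH^2+\|P_\Lambda W\|_\cX^2 .
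\]
Combined with \eqref{eq:garding}, it yields $\|W\|_\cH\lesssim\|P_\Lambda W\|_\cX$ uniformly for large $|\im\Lambda|$. For such $\Lambda$, the operator \eqref{eq:fredholm} is injective and hence invertible.

Now recall the analytic Fredholm theorem \cite[Theorem VI.14]{RS}: if $K(\Lambda)$ is a holomorphic family of compact operators on a connected open set and $I-K(\Lambda)$ is invertible at one point, then it is invertible outside a discrete set. We choose the line $\re\Lambda=-\g'$ to avoid this set.
\end{proof}

\subsection{Proof of Proposition \ref{prop:linear}}
Multiply $F$ by $\chi(4\rho/a_0)$ and extend it by zero to all $a\in\RR$, $R>0$. Choose $\g$ and $\g'$ in the interval $(m+e',m+e)$ such that Lemma \ref{lem:resolvent} applies.

\step{Step 1: A weighted $L^2$ solution.}
The function $G$ in \eqref{eq:W} is supported in $R\jy\le1$, and
\[
|\p_\vartheta^jG|\lesssim_jR^{m+e-\g'}\jy^{m+e-\nu}.
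\]
Integrating first in $\vartheta$, we find
\[
\int_\RR\|\p_\vartheta^jG\|_\cX^2\,d\vartheta\lesssim\int_\RR\jy^{2(\g'-\g)+\ep-2\nu-1}\,dy<\infty .
\]
The Fourier transform in $\vartheta$ and Lemma \ref{lem:resolvent} give a solution of \eqref{eq:W} with $\p_\vartheta^jW\in L^2(\RR;\cH)$ for every $j$. Taking its real and odd part, we may assume that $W$ is real and odd.

We return to $U=R^{\g'}W$. Since $\jy^{-2\g'-1-\nu}\lesssim\varpi_\pm$,
\begin{equation}\label{eq:L2}
\iint\big(|U|^2+\rho^2|U_a|^2\big)\rho^{-2\g'}\,\frac{da\,dt}{\rho^{1+\nu}}<\infty .
\end{equation}
(For the gradient term we use $\jy^{2-2\g'-1-\nu}\lesssim D\varpi_\pm$ when $\g'\ge\g+\ep/2$. In general, $\|\sqrt DW'\|_\cX$ controls it only with a weaker weight near $t=T$, and we recover it in Step 2. Only the bound on $U$ itself is needed below.)

The weight $\varpi_-$ is stronger. Since $2|\g-\g'|<\ep$, it gives
\begin{equation}\label{eq:trace}
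\iint_{K}|U_-|^2\,\frac{da\,dt}{T-t}<\infty
\end{equation}
for every compact set $K\subset\{t\le T\}\setminus\{(0,T)\}$.

\step{Step 2: Pointwise bounds.}
The system \eqref{eq:system} is invariant under $(a,R)\mapsto(\l a,\l R)$. Rescale the region $\rho\sim\l$ to $\rho\sim1$, and divide $U$ by $\l^{\g'}$. On the rescaled region, all $a$-derivatives of the coefficients and of the forcing are bounded up to $t=T$, and the coefficient $R^{2-\nu}D$ is bounded below. By \eqref{eq:L2}, $U$ is bounded in $L^2$ there. All these bounds are uniform in $\l\le1$.

The component $U_+$ solves a forward heat equation, so interior estimates hold for it up to the final time $t=T$. The component $U_-$ solves a backward heat equation. By the equation it is continuous in time with values in $H^{-2}_{\rm loc}$, and by \eqref{eq:trace} it vanishes at $t=T$. So interior estimates hold up to $t=T$ for $U_-$ as well.

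The components are coupled only through terms of order at most one. If $U\in L^2_tH^k_a$ locally, where $k\ge0$, these terms belong to $L^2_tH^{k-1}_a$. The standard local energy estimate for each scalar equation then gives $U\in L^2_tH^{k+1}_a\cap L^\infty_tH^k_a$ on a smaller region. Starting from $k=0$, iterating, and scaling back, we obtain
\[
|(\rho\p_a)^kU|\lesssim_k\rho^{\g'}\qquad\text{for all }k .
\]
The same argument applies to $R^{\g'}\p_\vartheta^jW$. At fixed $y$ we have $\p_\vartheta=-R\p_R-a\p_a$, so it follows that $U\in\cA^{\g'}$.

Hence $u\in\cA^{m+e'}$, and the equation gives $\p_tu\in\cA^{m-\nu+e'}$. The function $u$ is odd because $\T$ and $\N$ are even. \qed

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Correction to infinite order}

\begin{proposition}\label{prop:flat}
There exist an admissible $z$ and $\phi\in\cP$ such that $\cR(z,\phi)\in\cF^e$ for every $e$.
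\end{proposition}
\begin{proof}
Let $e_j=\sigma+j\sigma/2$. We construct admissible curves $z_j$ and functions $\phi_j\in\cP$ with
\[
\cR_j:=\cR(z_j,\phi_j)\in\cF^{e_j+\sigma/2}.
\]
The case $j=0$ is Proposition \ref{prop:consistent}(a).

Given $z_j$ and $\phi_j$, Proposition \ref{prop:linear} provides $\tilde u\in\cV^{e_j+\sigma/4}$ with $\cL\tilde u=-\cR_j$ for small $\rho$. Put $u_j=\chi(\rho/\rho_j)\tilde u$. Since $\p_t\rho\in\cA^{1-\nu}$, we have $u_j\to0$ in $\cV^{e_j}$ as $\rho_j\to0$.

Let $\pi_j$ and $E_j$ be given by Proposition \ref{prop:consistent}(b), and set $z_{j+1}=z_j+u_j$, $\phi_{j+1}=\phi_j-\pi_j$. Then
\[
\cR_{j+1}=(\cR_j+\cL u_j)+E_j .
\]
The first term vanishes for small $\rho$, and $E_j\in\cF^{e_j+\sigma}$. So $\cR_{j+1}\in\cF^{e_{j+1}+\sigma/2}$.

We choose $\rho_j$ so small that $|\p_a^ku_j|\le2^{-j-1}\ep_0\rho^{m-k}$ for $k\le3$, and that all seminorms involving at most $j$ derivatives of
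\[
u_j\in\cV^{e_j},\qquad\pi_j\in\cP,\qquad\cR_{j+1}-\cR_j=\cL u_j+E_j\in\cF^{e_j}
\]
are at most $2^{-j}$. Then $z_j$ converges to an admissible curve $z$, and $\phi_j$ converges to some $\phi\in\cP$.

For each $t<T$ the convergence is smooth, so $\cR_j\to\cR(z,\phi)$ pointwise. Consequently, for every $j$,
\[
\cR(z,\phi)=\cR_j+\sum_{i\ge j}(\cR_{i+1}-\cR_i)\in\cF^{e_j}.\qedhere
\]
\end{proof}

\subsection{An exact solution near the neck}
Let $z,\phi$ be as in Proposition \ref{prop:flat}, and write $r=\cR(z,\phi)$. Define
\[
g_0=\int_0^ar\times z_a\,da',\qquad g_1=r\times n .
\]
Then $g_0$ is even, $g_1$ is odd, and both belong to every $\cA^e$. By Lemma \ref{lem:geometry}, $X$ is a diffeomorphism on $|b|\le2$. So we may define
\[
\tilde\phi\big(X(a,b),t\big)=\chi(2a/a_0)\,\chi(b)\,\big(g_0+b\,g_1\big),
\]
and extend $\tilde\phi$ by zero.

Each spatial derivative of $X^{-1}$ is bounded by a negative power of $\rho$, while $g_0$ and $g_1$ vanish to infinite order in $\rho$. Hence $\tilde\phi$ is even, smooth for $t<T$, and all its spatial derivatives are bounded uniformly in time.

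For $|a|\le a_0/2$ we have
\[
\cU_z[\tilde\phi]=(r\times n)z_a-(r\times z_a)n=r .
\]
Thus $\cR(z,\phi+\tilde\phi)=0$ there. With $\phi_*=\phi+\tilde\phi$, Lemma \ref{lem:edges} gives
\begin{equation}\label{eq:exact}
X_t\times X_a=\p_a\big[(\psi_z+\phi_*)(X)\big]\qquad\text{for }|a|\le a_0/2,\ b=\pm\tfrac12 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:one}}

\step{Step 1: The patch.}
Fix a smooth convex domain $\hat\Om\subset\{|a|<8a_0,\ |b|<\frac12\}$ that is symmetric in each variable and agrees with the strip $|b|<\frac12$ for $|a|\le4a_0$. Set
\[
\Om_t=X(\hat\Om,t).
\]
By Lemma \ref{lem:geometry} this is a smooth Jordan domain, with $0\in\Om_t=-\Om_t$. By \eqref{eq:X} and the symmetry in $b$, its area equals $|\hat\Om|$ for all $t$.

The perimeter is bounded because $|X_a|\lesssim\rho^{m-1}$. Since $z-z_0\in\cV^\sigma$, the boundary and its velocity are uniformly smooth wherever $|a|$ is bounded below.

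On the edges, $|\k|\lesssim\rho^{-m}\le R^{-m}$. At $a=R$, the curvature of an edge is $R^{-m}$ times the curvature of $Z$ at $y=1$, up to a relative error $o(1)$ as $t\to T$. Also $\dist(0,\p\Om_t)\sim R^{1-m}$ by Lemma \ref{lem:geometry}. In view of \eqref{eq:beta} and \eqref{eq:z0}, these are the rates \eqref{eq:rates}.

\step{Step 2: The external flow.}
Choose $r_0>0$ so small that, for $t$ near $T$, the ball $B_{4r_0}$ meets $\overline{\Om_t}$ only at points with $|a|<a_0/2$. The difference $\psi_{\Om_t}-\psi_z$ is the potential of a bounded density supported outside this ball. Therefore
\[
\phi_{\rm in}=\chi(|x|/r_0)\big(\phi_*+\psi_z-\psi_{\Om_t}\big)
\]
is even, and its spatial derivatives are uniformly bounded. By \eqref{eq:exact}, equation \eqref{eq:contour} holds with $\phi_{\rm in}$ on $\p\Om_t\cap B_{r_0}$.

Let $\g$ parametrize $\p\Om_t$, and define a function $g$ on $\p\Om_t$ by
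\[
\p_ag=\g_t\times\g_a-\p_a\big[(\psi_{\Om_t}+\phi_{\rm in})(\g)\big],\qquad g\big(X(0,\tfrac12)\big)=0 .
\]
This function is single-valued because the area is constant. Its differential is invariant under $x\mapsto-x$, and hence so is $g$. It follows that $g$ vanishes on both edges for $|a|\le a_1$, where $a_1>0$ is fixed and $t$ is close to $T$.

On the set $|a|\ge a_1/2$, the function $g$ is uniformly smooth. Indeed, by the divergence theorem,
\[
\psi_{\Om_t}(\g(a))=\frac{c_\alpha}q\oint\frac{(\g(a')-\g(a))\times\g_a(a')}{|\g(a')-\g(a)|^{2\alpha}}\,da' .
\]
Near $a'=a$, the integrand is $|a'-a|^{q}$ times a uniformly smooth function. The rest of the curve has bounded length and stays at a fixed distance from $\g(a)$.

By Lemma \ref{lem:geometry}, this part of the boundary has a tubular neighborhood of fixed width that avoids the rest of $\p\Om_t$. Extend $g$ constantly along normals, and cut it off inside this neighborhood. We obtain a function $\phi_{\rm out}$ with uniformly bounded spatial derivatives and with trace $g$ on $\p\Om_t$.

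Then $\phi_{\rm in}+\phi_{\rm out}$ defines a smooth external flow, and \eqref{eq:contour} holds on the whole boundary. It remains to start at a time close enough to $T$ and relabel that time as $0$. \qed

\medskip
Since $|\p_tz|\lesssim|a|^{m-\nu}$ for small $a\neq0$ when $m\le\nu$, and $\p_tz$ is bounded otherwise, the curve has a limit at time $T$. By homogeneity, $z_0(a,T)=Ca^{m+i\mu}$ for $a>0$, with $C\neq0$. So $z(a,T)=Ca^{m+i\mu}(1+O(a^\sigma))$, and the width there is $\sim a^{1-m}$. This is the spiral cusp described in the introduction.

\subsection{Proof of Theorem \ref{thm:two}}
We use the same neck as a gap between two patches. Let $r_1=|z_0(2a_0,T)|$. By Proposition \ref{prop:profile}(ii) and the smallness of $\ep_0$ and $a_0$, for $t$ near $T$ the circle $|x|=r_1$ crosses each edge of $\Om_t$ transversally at two points. So $B_{r_1}\setminus\overline{\Om_t}$ consists of two Jordan domains, exchanged by $x\mapsto-x$, and each has two corners.

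Round off the corners of one of them, smoothly in time. Its area then has a bounded time derivative, since
\[
\int|X_t\times X_a|\,da\lesssim\int\rho^{2m-\nu-1}\,da\qquad\text{and}\qquad2m>\nu .
\]
For $t$ near $T$ we can therefore make the area constant by a small normal perturbation of the circular arc, with bounded velocity. Call the resulting domain $D_t'$.

Near the origin, the complement of $D_t'\cup(-D_t')$ is the neck. Hence $\psi_{D_t'\cup(-D_t')}+\psi_z$ has uniformly bounded spatial derivatives there. By \eqref{eq:exact}, equation \eqref{eq:contour} holds near the origin with the opposite sign, for a suitable uniformly smooth external stream function.

Let $D_t$ be the reflection of $D_t'$ in the horizontal axis. A reflection reverses the sign of $\g_t\times\g_a$ and preserves the kernel. So $D_t\cup(-D_t)$ satisfies \eqref{eq:contour} near the origin. Each of its two components has constant area. Step 2 of the previous proof, applied to each boundary curve, extends the external flow to the whole plane. The rates follow as in Step 1. \qed

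\end{document}
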